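\documentclass[11pt,letterpaper]{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\title{Anosov maps preserving rigid geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an expanding map, or an Anosov diffeomorphism of a manifold homeomorphic to an infra-nilmanifold, preserves a smooth rigid geometric structure if and only if it is smoothly conjugate to an affine map. More generally, this holds for every transitive Anosov map of a closed manifold whose fundamental group has no nonabelian free subgroup.
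\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of positive dimension, and smooth means $C^\infty$. For a smooth local diffeomorphism $f\colon M\to M$, let $\wh M$ be the space of its full orbits $(x_j)_{j\in\Z}$. We call $f$ an \emph{Anosov map} if the pullback of $TM$ to $\wh M$ has a continuous invariant splitting $E^s\oplus E^u$ and there are constants $C>0$ and $0<\tau<1$ with
\[
  \|Df^j|_{E^s}\|\leq C\tau^j,
  \qquad
  \|(Df^j|_{E^u})^{-1}\|\leq C\tau^j,
  \qquad \forall j\geq0.
\]
The invertible Anosov maps are the Anosov diffeomorphisms, and those with $E^s=0$ are the expanding maps.

Affine maps of infra-nilmanifolds are topological models for all expanding maps \cite{Shu69,Fra70,Gro81} and for all Anosov diffeomorphisms of infra-nilmanifolds \cite{Fra70,Man74}. They are usually not smooth models. Periodic data obstruct a differentiable conjugacy, and both kinds of maps occur on exotic tori \cite{FJ78a,FJ78b}.

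Gromov \cite{Gro88} introduced \emph{rigid geometric structures}. They include affine and projective connections, pseudo-Riemannian metrics, and conformal structures in dimension at least three; the definition is recalled in Section~\ref{sec killing}. D'Ambra and Gromov \cite{DG91} proposed that sufficiently chaotic systems preserving such a structure can be classified. For Anosov maps, this is the following problem.
\begin{quote}\itshape
Is an Anosov map that preserves a smooth rigid geometric structure smoothly conjugate to an affine map of an infra-nilmanifold?
\end{quote}
Benoist and Labourie \cite{BL93} gave a positive answer for transitive Anosov diffeomorphisms that preserve an affine connection and whose stable and unstable distributions are smooth. Fang \cite{Fan12} gave one for expanding maps, assuming that the structure is topologically complete. Without such extra hypotheses the problem has, to our knowledge, remained open both for expanding maps and for Anosov diffeomorphisms of tori. In this note we solve it for all expanding maps and on every manifold known to carry an Anosov diffeomorphism.

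\begin{mainthm}\label{theorem main}
Let $f\colon M\to M$ be a transitive Anosov map preserving a smooth rigid geometric structure $\sigma$. Suppose that $\pi_1(M)$ has no nonabelian free subgroup. Then there are an infra-nilmanifold $\Gamma\backslash N$, a hyperbolic affine endomorphism $\alpha$ of $\Gamma\backslash N$, and a smooth diffeomorphism $h\colon M\to\Gamma\backslash N$ with
\[
  h\circ f=\alpha\circ h.
\]
Moreover, $h_*\sigma$ lifts to a left-invariant structure on $N$, and $h$ conjugates every diffeomorphism preserving $\sigma$ to an affine map.
\end{mainthm}

\begin{mainthm}\label{theorem known}
Let $f$ be a smooth expanding map of a closed connected manifold, or a smooth Anosov diffeomorphism of a manifold homeomorphic to an infra-nilmanifold. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $f$ preserves a smooth rigid geometric structure.
\item $f$ preserves a smooth affine connection.
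\item $f$ is smoothly conjugate to an affine map of an infra-nilmanifold.
\end{enumerate}
\end{mainthm}

Geometric structures are understood to be of algebraic type, as is customary. We assume no regularity of $E^s$ and $E^u$, no completeness, and no invariant volume. The condition on $\pi_1(M)$ is necessary for the conclusion of Theorem~\ref{theorem main}. We do not prove that this condition, or transitivity, holds automatically, and so the problem on an arbitrary manifold is reduced to these two topological questions.

The argument starts from Zhang's proof that holomorphic expanding maps are affine \cite{Zha26}. Zhang conjugates the deck group by iterates of the lifted map and takes the $C^0$ closure. This gives a simply transitive nilpotent group preserving the complex structure, and the conjugacy is smooth because it inverts an orbit map. For a diffeomorphism, these conjugates do not enlarge the deck group, so we take the closure in the Zariski topology instead. Three facts make this possible. First, hyperbolicity forces every formal Killing field of $\sigma$ to extend to the universal cover. Second, the periodic points produce a nilpotent algebra of Killing fields that is transitive and complete. Third, since $f$ has finitely many points of each period, the deck group acts virtually unipotently on this algebra.

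We also borrow several classical ideas. Killing fields are extended by parallel transport of jets, as in \cite{Nom60,Amo79,Gro88}. The hyperbolic part of a return map is used as in \cite{BFL92,BL93}. Lemma~\ref{lemma livsic} is a variant of an argument of Liv\v sic \cite{Liv72}, and completeness is proved along an invariant flag, in the spirit of \cite{FGH81}.

\section{Proof of Theorem~\ref{theorem main}}

Put $n=\dim M$. Fix a Riemannian metric on $M$, and lift it, together with $\sigma$, to the universal cover $\wt M$. Let $\Gamma$ be the deck group and let $F$ be a lift of $f$. We use the following standard facts; see \cite{Prz76,AH94}. An Anosov map has the shadowing property and has finitely many points of each period. If it is transitive, its periodic points are dense. The lift $F$ is a uniformly hyperbolic diffeomorphism of $\wt M$, and its stable and unstable manifolds have local product structure.

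We call $p\in\wt M$ \emph{periodic} if it lies over a periodic point of $f$. Such points are dense. Each is fixed by some $\gamma F^j$, with $\gamma\in\Gamma$ and $j\geq1$, whose derivative at that point is hyperbolic.

Since $F\Gamma F^{-1}\subseteq\Gamma$, the increasing union
\[
  \Gamma_\infty:=\bigcup_{j\geq0}F^{-j}\Gamma F^j
\]
is a normal subgroup of $\Pi:=\langle\Gamma,F\rangle$ with cyclic quotient. All elements of $\Pi$ preserve $\sigma$. Finitely generated subgroups of $\Gamma_\infty$ embed in $\Gamma$, and $[\Pi,\Pi]\subseteq\Gamma_\infty$. Hence $\Pi$ has no nonabelian free subgroup.

\subsection{Killing fields}\label{sec killing}
We recall the definitions from \cite{Gro88,Fer02}. For $r\geq1$, let $\mathcal D^r$ be the real algebraic group of $r$-jets of diffeomorphisms of $(\R^n,0)$. A \emph{geometric structure} of order $r$ is a smooth $\mathcal D^r$-equivariant map $\sigma$ from the bundle of $r$-frames to a smooth real algebraic variety $Z$ on which $\mathcal D^r$ acts algebraically. Equivalently, it is a section of the associated bundle with fiber $Z$. For $l\geq r$, let $I^l_x$ be the real algebraic group of $l$-jets of diffeomorphisms that fix $x$ and preserve the $(l-r)$-jet of $\sigma$ at $x$. The structure is \emph{rigid} if there is $k\geq r$ such that $I^{k+1}_x\to I^k_x$ is injective for every $x$. Fix such a $k$.

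The Lie derivative $PV:=\mathcal L_V\sigma$ is a linear differential operator of order at most $r$ on vector fields. It takes values in the pullback $E$ by $\sigma$ of the vertical tangent bundle, and it commutes with local diffeomorphisms preserving $\sigma$. A \emph{Killing field} is a solution of $PV=0$. A \emph{formal Killing field} at $x$ is an infinite jet $j^\infty_xV$ with $j^\infty_xPV=0$. We have
\[
  \Lie(I^l_x)=\{j^l_xV: V(x)=0,\ j^{l-r}_xPV=0\}.
\]

Let $J$ be the bundle of $k$-jets of vector fields. By rigidity, the bundle map $j^{k+1}V\mapsto j^{k+1-r}PV$ is injective on the kernel of $J^{k+1}TM\to J$. Choose a smooth left inverse $b$ with values in this kernel. Then
\[
  j^{k+1}V=a(j^kV)+b(j^{k+1-r}PV),
\]
where $a\colon J\to J^{k+1}TM$ is a smooth splitting of the projection. Differentiating repeatedly gives smooth bundle maps $a_l$ and $b_l$ such that
\begin{equation}\label{equation jets}
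  j^lV=a_l(j^kV)+b_l(j^{l-r}PV),\qquad l>k.
\end{equation}
Through the inclusion $J^{k+1}TM\subset J^1J$, the splitting $a$ defines a linear connection $\nabla s=j^1s-a(s)$ on $J$, and
\begin{equation}\label{equation connection}
  \nabla(j^kV)=b(j^{k+1-r}PV).
\end{equation}
If $s$ is parallel, then $j^1s$ takes values in $J^{k+1}TM$, so $s$ is the $k$-jet of a vector field. We lift all these objects to $\wt M$. The connection need not be $F$-invariant.

\begin{lemma}\label{lemma extension}
Every formal Killing field at a point of $\wt M$ is the jet of a Killing field defined on all of $\wt M$. A Killing field on $\wt M$ is determined by its $k$-jet at any one point.
\end{lemma}

\begin{proof}
The second assertion follows from \eqref{equation connection}. Let $K_x\subseteq J_x$ be the space of $k$-jets of formal Killing fields at $x$.

Fix $\varepsilon$ smaller than the injectivity radius of $M$. For $\xi\in J_x$, let $s_\xi$ be the section of $J$ over $B(x,\varepsilon)$ obtained from $\xi$ by radial parallel transport, and let $V_\xi$ be its projection to $T\wt M$. Since $M$ is compact, $\|V_\xi\|_{C^m}\leq C_m|\xi|$ with $C_m$ independent of $x$. Suppose that $\xi=j^k_xV$ and $j^\infty_xPV=0$. By \eqref{equation connection}, the difference $j^kV-s_\xi$ vanishes to infinite order at $x$, so $j^\infty_xV_\xi=j^\infty_xV$. Therefore
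\begin{equation}\label{equation K}
  K_x=\{\xi\in J_x: j^k_xV_\xi=\xi,\ j^l_xPV_\xi=0\text{ for all }l\}.
\end{equation}
Taylor's formula now gives, for all $l$ and $m$,
\begin{equation}\label{equation flat}
  |j^l_yPV_\xi|\leq C_{l,m}\,|\xi|\,d(x,y)^m,
  \qquad \xi\in K_x,\quad d(x,y)<\varepsilon.
\end{equation}

We claim that parallel transport along a smooth path $c$ in a stable manifold, from $x$ to $y$, maps $K_x$ into $K_y$. Let $\xi\in K_x$ and set
\[
  \xi_j=F^j_*\xi\in K_{F^jx},\qquad V_j=F^{-j}_*V_{\xi_j}.
\]
The path $F^jc$ has length $O(\tau^j)$. Thus, for large $j$, the field $V_j$ is defined near $c$, and $j^k_xV_j=\xi$. The actions of $F$ on $J$ and on $J^lE$ descend to $M$, so they and their inverses are bounded by a constant $\Lambda_l$. By \eqref{equation flat},
\[
  \sup_c|j^lPV_j|=O\bigl(\Lambda_l^{2j}\tau^{mj}\bigr)
  \qquad\text{for every }m.
\]
Since $\Lambda_l$ does not depend on $m$, the left side tends to zero for every $l$. By \eqref{equation connection}, the jets $j^k_yV_j$ converge to the parallel transport $\xi'$ of $\xi$ along $c$. By \eqref{equation jets}, all higher jets of $V_j$ at $y$ converge as well. Their limit is a formal Killing field with $k$-jet $\xi'$, which proves the claim. The same argument with $F^{-1}$ applies to paths in unstable manifolds.

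By local product structure and connectedness, $\dim K_x$ is constant. At a given point $x$, finitely many of the equations \eqref{equation K} define $K_x$. At nearby points $y$, their solution space contains $K_y$ and has dimension at most $\dim K_x$, so it equals $K_y$. Thus $K$ is a smooth subbundle of $J$. By the claim, it is preserved by covariant differentiation along $E^s$ and along $E^u$, hence in every direction.

By \eqref{equation connection}, each $\xi\in K_x$ extends to a section that is parallel to infinite order at $x$. The curvature of $\nabla$ therefore vanishes on $K$. As $\wt M$ is simply connected, $\xi$ extends to a global parallel section of $K$. This section has the form $j^kV$, and $PV=0$ because $k\geq r$. By \eqref{equation jets}, $j^\infty_xV$ is the only formal Killing field with $k$-jet $\xi$.
\end{proof}

\subsection{A transitive nilpotent algebra}
Let $\fg$ be the finite-dimensional Lie algebra of Killing fields on $\wt M$. For a diffeomorphism $\pi$ of $\wt M$ preserving $\sigma$, write $\rho(\pi)=\pi_*\in\Aut(\fg)$. Let $L$ be the real Zariski closure of $\rho(\Pi)$. Its identity component $L^0$, in the usual topology, has finite index.

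The Tits alternative \cite{Tit72} states that a linear group in characteristic zero either contains a nonabelian free group or is virtually solvable. Hence $L^0$ is solvable. This is the only use of the hypothesis on $\pi_1(M)$. Define
\[
  \fs:=\{V\in\fg:\ad V\in\Lie(L)\},\qquad \fu:=[\fs,\fs].
\]
Both algebras are $\Pi$-invariant. The algebra $\fs$ is a central extension of a solvable algebra. It is therefore solvable, and $\fu$ is nilpotent. For a subspace $\mathfrak a\subseteq\fg$, write $\mathfrak a(x)=\{V(x):V\in\mathfrak a\}$.

We need the real Jordan decomposition; see \cite[Section~4.3]{Mor05}. Every element of a real linear algebraic group is uniquely a commuting product of an elliptic, a hyperbolic and a unipotent element of the group. All real powers of the hyperbolic part belong to the group, and algebraic homomorphisms respect the decomposition.

\begin{lemma}\label{lemma delta}
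For each periodic point $p\in\wt M$ there is $\delta_p\in\fs$ that vanishes at $p$ and has invertible linear part there. Moreover, $\fu(p)=T_p\wt M$ for some $p$.
\end{lemma}

\begin{proof}
Let $\pi\in\Pi$ fix $p$ with $D_p\pi$ hyperbolic, and let $g_l$ be the hyperbolic part of $j^l_p\pi\in I^l_p$. The elements $\log g_l\in\Lie(I^l_p)$ are compatible under truncation, so they define a formal Killing field vanishing at $p$. By Lemma~\ref{lemma extension}, it is the jet of some $\delta_p\in\fg$. The eigenvalues of $D_p\delta_p$ are the numbers $\log|\lambda|\neq0$, where $\lambda$ runs over the eigenvalues of $D_p\pi$.

The group $I^{k+1}_p$ acts algebraically on $J_p$, and $j^{k+1}_p\pi$ acts on the subspace $K_p\cong\fg$ by $\rho(\pi)$. The time-$t$ map of $\delta_p$ has jet $g_{k+1}^t$ at $p$ and acts on $\fg$ by $\exp(-t\ad\delta_p)$. Thus $\exp(-t\ad\delta_p)$ is the $t$-th power of the hyperbolic part of $\rho(\pi)$. It lies in $L$, so $\delta_p\in\fs$.

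Now choose a periodic point $p$ in the open set where $\dim\fs(x)$ is maximal. Near $p$ the spaces $\fs(x)$ form a smooth subbundle, of which $\delta_p$ is a section vanishing at $p$. The image of $D_p\delta_p$ is therefore contained in $\fs(p)$, and so $\fs(p)=T_p\wt M$. Since $[V,\delta_p](p)=D_p\delta_p(V(p))$ for $V\in\fs$, we also have $\fu(p)=T_p\wt M$.
\end{proof}

To pass from one point to all points, we use the following lemma.

\begin{lemma}\label{lemma livsic}
Let $g$ be an Anosov map of a closed connected manifold, with dense periodic points. Let $u\geq0$ be a continuous function satisfying $u\circ g=e^\varphi u$ with $\varphi$ smooth. Then $u$ is identically zero or everywhere positive. In particular, continuous $g$-invariant functions are constant.
\end{lemma}

\begin{proof}
Suppose that $u\geq c>0$ on a small ball $B(x_0,\varepsilon)$. Choose $\eta$ so that $\eta$-pseudo-orbits are $\varepsilon$-shadowed. By connectedness and the density of periodic points, there is $\nu$ such that every point can be reached from $x_0$ by an $\eta$-pseudo-orbit of length at most $\nu$.

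Let $p$ have period $j$ and $u(p)>0$. Then the sum of $\varphi$ over the orbit of $p$ is zero. Shadow a pseudo-orbit that goes from $x_0$ to $p$ and then follows $p$ forever. This gives $x\in B(x_0,\varepsilon)$ and $i\leq\nu$ with $g^ix\in W^s_\varepsilon(p)$. The orbits of $g^ix$ and $p$ approach each other exponentially. Hence
\[
  \Bigl|\sum_{t=0}^{i+lj-1}\varphi(g^tx)\Bigr|\leq C',\qquad l\geq0,
\]
with $C'$ independent of $p$ and $l$. It follows that $u(p)=\lim_l u(g^{i+lj}x)\geq ce^{-C'}$. By density, this bound holds on the whole open set $\{u>0\}$, which is therefore also closed.

For the last assertion, apply the first to $v-\min v$, where $v$ is invariant.
\end{proof}

We shall twice pass to a finite cover. Let $\Pi'$ be a normal subgroup of $\Pi$ such that $\Gamma'=\Gamma\cap\Pi'$ has finite index in $\Gamma$. For $\gamma\in\Gamma$, we have $F\gamma F^{-1}\in\Gamma'$ if and only if $\gamma\in\Gamma'$. Hence $F$ induces an Anosov map of $\Gamma'\backslash\wt M$ that sends each fiber over $M$ bijectively to a fiber. This map and its iterates have dense periodic points.

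Set $\Pi_0=\Pi\cap\rho^{-1}(L^0)$ and $\Gamma_0=\Gamma\cap\Pi_0$. Choose a positive power $F_0$ of $F$ in $\Pi_0$, and let $f_0$ be the map it induces on $M_0=\Gamma_0\backslash\wt M$. By Lie's theorem, $\rho(\Pi_0)$ is triangularizable over $\C$.

\begin{lemma}\label{lemma transitive}
We have $\fu(x)=T_x\wt M$ for every $x\in\wt M$.
\end{lemma}

\begin{proof}
Consider the complex span of the $n$-vector fields $V_1\wedge\dots\wedge V_n$ with $V_i\in\fu$. It is nonzero by Lemma~\ref{lemma delta}, and it is a quotient of the triangularizable representation $\Lambda^n\fu_\C$ of $\Pi_0$. It therefore contains some $w\neq0$ with $\pi_*w=\chi(\pi)w$ for a character $\chi\colon\Pi_0\to\C^*$. Thus
\[
  |w(\pi x)|=|\chi(\pi)|^{-1}\,|\det D_x\pi|\,|w(x)|,\qquad\pi\in\Pi_0.
\]
Using a partition of unity, choose a smooth function $\beta>0$ with $\beta\circ\gamma=|\chi(\gamma)|\beta$ for all $\gamma\in\Gamma_0$. Then $u=\beta|w|$ descends to $M_0$. So does the smooth function
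\[
  e^{\varphi(x)}:=|\chi(F_0)|^{-1}\,|\det D_xF_0|\,\frac{\beta(F_0x)}{\beta(x)},
\]
because $\chi(F_0\gamma F_0^{-1})=\chi(\gamma)$. We have $u\circ f_0=e^\varphi u$. By Lemma~\ref{lemma livsic}, $w$ vanishes nowhere.
\end{proof}

\subsection{Completeness}
Refine the lower central series of $\fu$ to a $\Pi_0$-invariant flag
\[
  0=\fu_0\subset\fu_1\subset\dots\subset\fu_q=\fu,
  \qquad [\fu,\fu_i]\subseteq\fu_{i-1},
\]
whose quotients $W_i=\fu_i/\fu_{i-1}$ are irreducible real representations of $\Pi_0$. By triangularizability, $W_i$ can be identified with $\R$ or $\C$ so that $\Pi_0$ acts by multiplication by a character $\chi_i$.

The local flows of $\fu$ preserve each $\fu_i$ and act trivially on each $W_i$. By Lemma~\ref{lemma transitive}, their compositions join any two points. Hence $D_i(x):=\fu_i(x)$ is a smooth subbundle, and the kernel of the evaluation map
\begin{equation}\label{equation evaluation}
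  W_i\longrightarrow D_i(x)/D_{i-1}(x)
\end{equation}
does not depend on $x$. This kernel is then $\Pi_0$-invariant. Consequently, either $D_i=D_{i-1}$, or \eqref{equation evaluation} is an isomorphism at every point. In the second case we call $i$ \emph{essential}.

Let $U$ be the simply connected nilpotent group whose algebra of right-invariant vector fields is $\fu$, and put $U_i=\exp\fu_i$. By Palais's theorem \cite{Pal57}, a finite-dimensional Lie algebra of complete vector fields integrates to a smooth action of the corresponding simply connected group.

\begin{lemma}\label{lemma complete}
Every vector field in $\fu$ is complete.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{equation split}
  D_i=(D_i\cap E^s)\oplus(D_i\cap E^u).
\end{equation}
The bundle $D_i$ defines a continuous invariant subbundle over the space of full orbits of $f_0$. It splits in this way over periodic orbits, which are dense in that space. Since $\dim(D_i\cap E^s)+\dim(D_i\cap E^u)$ is upper semicontinuous, \eqref{equation split} holds over every orbit, and hence on $\wt M$.

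Assume inductively that the fields in $\fu_{i-1}$ are complete, so that $U_{i-1}$ acts on $\wt M$. Let $T(V,x)$ denote the domain of the maximal integral curve of $V$ through $x$. We claim that
\begin{equation}\label{equation lifetime}
  T(V+V',x)=T(V,x),\qquad V\in\fu_i,\quad V'\in\fu_{i-1}.
\end{equation}
Indeed, the curve $g(t)=\exp(t(V+V'))\exp(-tV)$ lies in $U_{i-1}$, and it is generated by the time-dependent field $V+V'-g(t)_*V\in\fu_{i-1}$. If $c(t)$ is an integral curve of $V$, then $g(t)c(t)$ is an integral curve of $V+V'$. This gives one inclusion in \eqref{equation lifetime}, and the other follows by symmetry.

Fix $V\in\fu_i$ and $x\in\wt M$. If $i$ is not essential, then $V+V'$ vanishes at $x$ for some $V'\in\fu_{i-1}$, and so $T(V,x)=\R$.

Suppose that $i$ is essential. By \eqref{equation split}, there is a stable or unstable vector $v\in D_i(x)\setminus D_{i-1}(x)$. Choose the sign and $\gamma_j\in\Gamma_0$ so that $\pi_j=\gamma_jF_0^{\pm j}$ satisfies $|D\pi_j(v)|\to0$ and the points $x_j=\pi_jx$ stay in a compact set. The inverse of \eqref{equation evaluation} is bounded on this compact set, so $\chi_i(\pi_j)\to0$. We can therefore write
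\[
  (\pi_j)_*V=V_j+V_j',\qquad V_j\to0\text{ in }\fu_i,\quad V_j'\in\fu_{i-1}.
\]
By \eqref{equation lifetime}, $T(V,x)=T((\pi_j)_*V,x_j)=T(V_j,x_j)$. The last set contains any given bounded interval when $j$ is large. Thus $T(V,x)=\R$.
\end{proof}

It follows that $U$ acts transitively on $\wt M$, and $\Pi$ normalizes this action. Since $\wt M$ is simply connected, the stabilizers are connected. In particular, $\wt M$ is diffeomorphic to $\R^n$. We shall use that, in a simply connected nilpotent Lie group, any intersection of connected Lie subgroups is connected.

\subsection{The closure of the deck group}
Let $\Pi_1$ be the set of $\pi\in\Pi_0$ such that $\rho(\pi)$ is unipotent. It is the common kernel of the diagonal characters of $\rho|_{\Pi_0}$, and it is a normal subgroup of $\Pi$.

\begin{lemma}\label{lemma unipotent}
The group $\Gamma_1:=\Gamma\cap\Pi_1$ has finite index in $\Gamma$.
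\end{lemma}

\begin{proof}
We first show that $\pi\in\Pi_0$ has a fixed point if $\chi_i(\pi)\neq1$ for all essential $i$. Suppose that $\pi$ preserves an orbit $O$ of $U_i$, as it does for $i=q$. If $i$ is not essential, $O$ is a single $U_{i-1}$-orbit. If $i$ is essential, the stabilizers in $U_i$ are connected and have Lie algebra in $\fu_{i-1}$. The $U_{i-1}$-orbits in $O$ then form an affine space over $W_i$, on which $\pi$ acts with linear part $\chi_i(\pi)\neq1$. In both cases $\pi$ preserves an orbit of $U_{i-1}$. Descending to $i=0$ gives a fixed point.

Choose a periodic point of $f_0$, of period $j$, and a lift $\pi$ of $f_0^j$ fixing a point above it. Then $\pi\in\Pi_0$, and hyperbolicity gives $|\chi_i(\pi)|\neq1$ for every essential $i$. Let $\gamma\in\Gamma_0$. For all but finitely many $l\in\Z$, we have $|\chi_i(\gamma^l\pi)|\neq1$ for every essential $i$, so $\gamma^l\pi$ has a fixed point.

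The map $f_0^j$ has finitely many fixed points, and two of its lifts that fix points above the same point of $M_0$ are conjugate by an element of $\Gamma_0$. Thus $\gamma^l\pi$ and $\gamma^{l'}\pi$ are conjugate in $\Pi_0$ for some $l\neq l'$. Every character of $\Pi_0$ therefore sends $\gamma$ to a root of unity. Since $\Gamma_0$ is finitely generated, each diagonal character of $\rho|_{\Pi_0}$ has finite image on $\Gamma_0$.
\end{proof}

\begin{lemma}\label{lemma closure}
There is a simply connected nilpotent Lie group $N$ of diffeomorphisms of $\wt M$ that acts smoothly and simply transitively and contains $\Gamma_1$ as a lattice. Conjugation by each element of $\Pi$ is a Lie group automorphism of $N$.
\end{lemma}

\begin{proof}
Let $R\subseteq\Aut(\fu)=\Aut(U)$ be the real Zariski closure of the group generated by the inner automorphisms and $\rho(\Pi_1)|_{\fu}$. These automorphisms act trivially on every $W_i$, so $R$ is unipotent. It is normalized by $\rho(\Pi)|_{\fu}$. Let $\wh U$ be the group of diffeomorphisms $\phi$ of $\wt M$ such that $\phi_*\fu=\fu$ and $\phi_*|_{\fu}\in R$. It contains $\Gamma_1$.

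Fix $o\in\wt M$, with stabilizer $H\subseteq U$, and let $B\subseteq R$ be the subgroup preserving $H$. It is a unipotent real algebraic group, hence connected and simply connected. An element $\phi\in\wh U$ fixing $o$ satisfies $\phi(go)=\phi_*(g)o$ for $g\in U$, and $\phi_*\in B$. Thus $\wh U$ is the image of the simply connected nilpotent group $U\ltimes B$ under its action on $U/H=\wt M$. The kernel of this action is the intersection of the conjugates of $H\rtimes B$, so it is connected. Hence $\wh U$ is a simply connected nilpotent Lie group acting smoothly. Its Lie algebra consists of the vector fields that normalize $\fu$ and induce a derivation in $\Lie(R)$. This algebra is $\Pi$-invariant, so $\Pi$ acts on $\wh U$ by Lie group automorphisms.

The subgroup $\Gamma_1\subset\wh U$ is discrete, because it acts freely and properly discontinuously. Let $N$ be its Zariski closure in $\wh U$, that is, the smallest connected Lie subgroup containing it. By Malcev's theorem, a discrete subgroup of a simply connected nilpotent Lie group is a cocompact lattice in its Zariski closure \cite[Chapter~II]{Rag72}. It follows that $N$ acts properly on $\wt M$. Its stabilizers are compact, hence trivial. The closed aspherical manifolds $\Gamma_1\backslash N$ and $\Gamma_1\backslash\wt M$ have the same fundamental group, so $\dim N=n$. All orbits of $N$ are therefore open, and the action is transitive.

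Finally, if $\pi\in\Gamma$ or $\pi=F$, then $\pi\Gamma_1\pi^{-1}\subseteq\Gamma_1$. Hence $\pi N\pi^{-1}\subseteq N$, with equality by dimension.
\end{proof}

Identify $\wt M$ with $N$ through an orbit map, which is a smooth diffeomorphism. By Lemma~\ref{lemma closure}, $\Pi$ becomes a group of affine maps of $N$, and $\Gamma_1$ becomes a lattice of left translations. Thus $\Gamma\backslash N$ is an infra-nilmanifold. The identification descends to a diffeomorphism $h\colon M\to\Gamma\backslash N$ that conjugates $f$ to an affine map $\alpha$. Write $F=\ell_{g_0}\circ A$, where $\ell_g$ is left translation by $g$ and $A\in\Aut(N)$. At a point of period $j$ in $\Gamma_1\backslash N$, the derivative of the return map in a left-invariant frame is $(D_eA)^j$. Hence $A$ is hyperbolic.

We next show that $\sigma$ is left-invariant. Fix an $r$-frame $\omega$ at $e$, write $A_*\omega=\omega\cdot d$ with $d\in\mathcal D^r$, and define
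\[
  z\colon\Gamma_1\backslash N\to Z,\qquad z(g)=\sigma\bigl((\ell_g)_*\omega\bigr).
\]
Since $F\circ\ell_g=\ell_{F(g)}\circ A$ and $F$ preserves $\sigma$, we have $z\circ F=d\cdot z$. Let $S$ be the Zariski closure of $\langle d\rangle$, and choose $m\geq1$ with $d^m\in S^0$. If $g$ is periodic, the stabilizer of $z(g)$ in $S$ is an algebraic subgroup containing a positive power of $d$, so it contains $S^0$. By the density of periodic points, $z\circ F^m=z$. Lemma~\ref{lemma livsic} shows that $z$ is constant, as required.

It remains to show that diffeomorphisms preserving $\sigma$ are affine. The algebra $\fn$ generating the left translations is now contained in $\fg$. Its weights on $\fg_\C$ form a finite set of linear forms on $\fn/[\fn,\fn]$, invariant under the hyperbolic map $A$. They all vanish, so $\rho(N)$ is unipotent. It is then the Zariski closure of its cocompact subgroup $\rho(\Gamma_1)$, and hence the identity component of the Zariski closure of $\rho(\Gamma)$.

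Let $\phi$ be a lift of a diffeomorphism of $M$ preserving $\sigma$. Since $\phi$ normalizes $\Gamma$, the map $\rho(\phi)$ normalizes $\rho(N)$, and so $\ad(\phi_*\fn)=\ad\fn$. The center of $\fg$ is trivial, because a field commuting with $\delta_p$ vanishes at $p$ and periodic points are dense. Thus $\phi_*\fn=\fn$, and $\phi$ is affine. The proof of Theorem~\ref{theorem main} is complete.

\section{Proof of Theorem~\ref{theorem known}}

An expanding map is transitive \cite{Shu69}, and the fundamental group of its manifold has polynomial growth \cite{Fra70}. An Anosov diffeomorphism of a manifold homeomorphic to an infra-nilmanifold is transitive by the Franks--Manning theorem \cite{Fra70,Man74}, and the fundamental group is virtually nilpotent. In neither case does the fundamental group contain a nonabelian free group, so Theorem~\ref{theorem main} shows that (i) implies (iii).

All affine maps of a Lie group preserve the connection for which the left-invariant vector fields are parallel. This connection descends to every infra-nilmanifold, so (iii) implies (ii). Finally, (ii) implies (i) because an affine connection is a rigid geometric structure.

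\end{document}
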